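\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cM}{\mathcal M}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cI}{\mathcal I}
\newcommand{\cD}{\mathcal D}
\newcommand{\sE}{\mathsf E}
\newcommand{\sv}{\mathsf v}
\newcommand{\ii}{\mathrm i}
\newcommand{\one}{\mathbf 1}
\newcommand{\avg}[1]{\langle #1\rangle}\newcommand{\wick}[1]{{:}#1{:}}
\title{The Toda model in the $L^1$ phase: infinite volume limit\\ and the Fateev--Ribault formula}
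\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct the massless $\mathfrak{sl}_n$ Toda model, the vector-valued version of the Liouville model, in infinite volume on the hyperbolic plane, and we compute its one-point function. The results hold for every rank and in the full $L^1$ phase. The one-point function is the product of Gamma functions over the positive roots predicted by Fateev and Ribault.

The model is obtained by sending Dirichlet boundary values to infinity. Finite boundary values break the spin-three symmetry on which the prediction rests. We show that the violation is a sum of explicit terms, one for each edge of the Dynkin diagram. A comparison argument removes these terms when the boundary values diverge one root at a time.
\end{abstract}

\section{Introduction}

\subsection{Model and main results}

Let $n\ge2$ and $r=n-1$. Let $\sv_1,\dots,\sv_n$ be the standard basis of $\mathbb R^n$ and $\fa$ the hyperplane of vectors with coordinate sum zero. The simple roots are $e_k=\sv_k-\sv_{k+1}$ and the positive roots are $\sv_i-\sv_j$, $i<j$. The fundamental weights $\omega_k\in\fa$ are dual to the simple roots, and $\rho=\sum_k\omega_k$. The Toda model on the unit disc $\D$ is the measure on $\fa$-valued fields with formal density
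\begin{equation}\label{eq:formal}
\exp\Big[-\int_\D\Big(\frac1{8\pi}|\nabla\phi|^2+\mu\sum_{k=1}^r e^{b\,e_k\cdot\phi}\Big)dx\Big],\qquad \mu>0,\quad b\in(0,1).
\end{equation}
For $n=2$ this is the Liouville model of Hofstetter and Zeitouni \cite{HZ} without the mass term. Their coupling constant equals $8\pi b^2$, so $b\in(0,1)$ is the full $L^1$ phase. We put $q=b+1/b$ and $Q=q\rho$.

To define \eqref{eq:formal}, let $h$ be the $\fa$-valued Gaussian free field with zero boundary values,
\[
\E[(u\cdot h(x))(v\cdot h(y))]=(u\cdot v)\,G(x,y),\qquad G(x,y)=\log\Big|\frac{1-x\bar y}{x-y}\Big|^2 .
\]
Let $h_\epsilon$ denote circle averages. Let $M_k=\lim_{\epsilon\to0}\epsilon^{2b^2}e^{b\,e_k\cdot h_\epsilon}dx$ be the associated multiplicative chaos, which has mean $(1-|x|^2)^{2b^2}dx$; see \cite{RV}. For a bounded harmonic function $f\colon\D\to\fa$, let $\nu_f$ be the law of $\phi=h+f$ under the probability measure with density proportional to
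\[
\exp\Big[-\mu\sum_k\int_\D e^{b\,e_k\cdot f}dM_k\Big].
\]
The vertex operators are $V_\alpha(z)=\lim_{\epsilon\to0}\epsilon^{|\alpha|^2}e^{\alpha\cdot\phi_\epsilon(z)}$. Their correlation functions at distinct points are given by Girsanov's formula \eqref{eq:corr} below. They are positive when all charges satisfy the Seiberg bounds
\begin{equation}\label{eq:seiberg}
e_k\cdot\alpha<q,\qquad k=1,\dots,r .
\end{equation}
We write $f\to\infty$ if $\min_k\inf_\D\omega_k\cdot f\to\infty$.

\begin{theorem}\label{thm:limit}
As $f\to\infty$, the measures $\nu_f$ converge weakly to a probability measure $\nu$ on distributions on $\D$. Every correlation function whose charges satisfy \eqref{eq:seiberg} converges to a limit in $(0,\infty)$. The limits do not depend on how $f\to\infty$. For every conformal automorphism $\psi$ of $\D$, the map $\phi\mapsto\phi\circ\psi+Q\log|\psi'|^2$ preserves $\nu$.
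\end{theorem}

Thus $\phi+2Q\log(1-|z|^2)$ is a stationary field on the hyperbolic plane. We denote the limiting correlation functions by $\avg{\cdot}_\infty$. The main result is the following formula.

\begin{theorem}\label{thm:main}
Let $n\ge2$ and $b\in(0,1)$, and let $\alpha$ satisfy \eqref{eq:seiberg}. Then
\[
\avg{V_\alpha(z)}_\infty=U(\alpha)\,(1-|z|^2)^{-\alpha\cdot(2Q-\alpha)},
\]
where, with the product running over the positive roots,
\begin{equation}\label{eq:FR}
U(\alpha)=\Big(\pi\mu\frac{\Gamma(b^2)}{\Gamma(1-b^2)}\Big)^{-\alpha\cdot\rho/b}\prod_{e>0}\frac{\Gamma(1+b\,Q\cdot e)\,\Gamma(b^{-1}Q\cdot e)}{\Gamma(1+b\,(Q-\alpha)\cdot e)\,\Gamma(b^{-1}(Q-\alpha)\cdot e)} .
\end{equation}
\end{theorem}

The proof also gives a two-point function. Put
\begin{equation}\label{eq:params}
\beta=b^2,\qquad \kappa=1+\beta,\qquad a_j=b\,(Q-\alpha)\cdot(\sv_j-\sv_n),\quad j=1,\dots,n .
\end{equation}
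Let $\Theta_\alpha$ be the multiplicative convolution of the $n$ functions $y^{a_j}(1-y)^\beta/\Gamma(\kappa)$ on $(0,1)$, so that
\begin{equation}\label{eq:Theta}
\int_0^1y^{s-1}\Theta_\alpha(y)\,dy=\prod_{j=1}^n\frac{\Gamma(s+a_j)}{\Gamma(s+a_j+\kappa)} .
\end{equation}

\begin{theorem}\label{thm:two}
If $e_k\cdot\alpha<0$ for all $k$, then for $z\ne0$
\[
\frac{\avg{V_\alpha(0)V_{-b\omega_r}(z)}_\infty}{\avg{V_\alpha(0)}_\infty\avg{V_{-b\omega_r}(z)}_\infty}
=\Gamma(n\kappa)\,|z|^{2b\,\alpha\cdot\omega_r}\,\frac{\Theta_\alpha(|z|^2)}{(1-|z|^2)^{n\kappa-1}} .
\]
\end{theorem}

\begin{remark}
These theorems also describe the infinite volume limit of the flat massless model. Let $\phi_R$ be the field \eqref{eq:formal} on the disc of radius $R$ with zero boundary values. By scaling, $\phi_R(R\,\cdot)+2Q\log R$ has law $\nu_f$ with $f=2Q\log R$, so it converges to $\nu$. In particular, the one-point function at the centre is asymptotic to $U(\alpha)R^{-\alpha\cdot(2Q-\alpha)}$.
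\end{remark}

\subsection{Literature and further directions}

The article \cite{HZ} controls the massive Liouville model on the torus in the full $L^1$ phase by exploiting the sign and monotonicity of the interaction. It leaves aside the massless and infinite volume limits. These limits were studied for hierarchical models in \cite{HZ2,ABHZ}, and for the Euclidean sinh-Gordon model with $b^2<1/2$ in \cite{ABBD}. We also rely on monotonicity. For $n\ge3$, however, the chaoses of adjacent roots are negatively correlated, and the FKG argument of \cite{HZ} is not available. We use instead that the Langevin dynamics is cooperative in the coordinates $\omega_k\cdot\phi$. Couplings of this dynamics are a standard tool for gradient fields \cite{FS}.

For $n=2$, \eqref{eq:FR} is the formula of Zamolodchikov and Zamolodchikov for Liouville theory on the pseudosphere \cite{ZZ}. For general $n$ it is the one-point function of the basic discrete brane in the bootstrap analysis of Fateev and Ribault \cite{FR}. That analysis assumes that the boundary preserves the $W_n$ algebra.

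Rigorous exact formulas in Liouville theory began with the proof of the DOZZ formula \cite{KRV}, and include \cite{Remy,ARS}. Toda theories were constructed on the sphere in \cite{CRV}. For $\mathfrak{sl}_3$, the Ward identities were proved in \cite{CH} and the Fateev--Litvinov formula in \cite{Cercle}. The published exact structure constants with a bulk potential that we know of are confined to rank at most two. The point of the present work is that the rank is arbitrary.

The proof has three steps.
\begin{enumerate}
\item At finite boundary values we derive an exact second order identity. It is the spin-three Ward identity, with one extra term for each pair of adjacent roots. Its algebra is that of the Calogero--Sutherland kernel identities \cite{Sen,AMOS}; their relation to $W$ algebras is discussed in \cite{EPSS}.
\item Each extra term is a derivative with respect to the boundary values. We send the boundary values to infinity along the flag $\mathfrak{sl}_2\subset\mathfrak{sl}_3\subset\cdots$. At each stage monotonicity and an energy estimate remove one term.
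\item The limiting identity gives two families of shift relations for $U$. The first comes from a degenerate insertion, as in \cite{Teschner,KRV}. The second holds on the hyperplanes $e_k\cdot\alpha=0$ and is an analogue of the first of the equations of motion in \cite{HEM}. Since $\log U$ is concave, a Bohr--Mollerup argument finishes the proof.
\end{enumerate}
We use neither the reflection relations nor any known exact formula.

Other simple Lie algebras are not covered, since in general they have no current of spin three. We also do not treat the critical value $b=1$.

\subsection{Notation}

For $v\in\fa$ we write $v^l=\omega_l\cdot v$, so that $v=\sum_lv^le_l$. The order $v\le v'$ means $v^l\le v'^{\,l}$ for all $l$. A vector $\alpha$ is \emph{dominant} if $e_l\cdot\alpha\ge0$ for all $l$, and \emph{antidominant} if $-\alpha$ is dominant. A dominant vector is nonnegative and has nonnegative inner product with nonnegative vectors.

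We set $\omega_0=\omega_n=0$, $\varpi_0=0$, and
\[
\varpi_k=\omega_k-\frac k{k+1}\,\omega_{k+1}=\sum_{l\le k}\frac l{k+1}\,e_l ,\qquad 1\le k\le r .
\]
This is the last fundamental weight of $\fa_k=\operatorname{span}(e_1,\dots,e_k)$. We call $k$ the \emph{colour} of $M_k$. The disc of radius $s$ about the origin is $D_s$.

\section{Convexity and comparison inequalities}

\subsection{Weights and sources}

A \emph{weight} is a family $w=(w_1,\dots,w_r)$ of nonnegative functions on $\D$. Put
\[
\cM^0_l=\mu e^{b\,e_l\cdot f}M_l,\qquad \cM_l=w_l\cM_l^0,\qquad \cM=\sum_l\cM_l,\qquad \cZ(w,f)=\E e^{-\cM(\D)} .
\]
Likewise $\cM^0=\sum_l\cM_l^0$. For a family $v=(v_l)$ we write $\cM(v)=\sum_l\cM_l(v_l)$. Let $\avg\cdot$ be the expectation with density $e^{-\cM(\D)}/\cZ$. Let $\varrho_l=\avg{\cM_l}$, and let $m=m[w,f]$ be the mean of $\phi$. For bounded $w$, Gaussian integration by parts gives
\begin{equation}\label{eq:mean}
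m^l=f^l-b\,G\varrho_l,\qquad \Delta m^l=4\pi b\,\varrho_l .
\end{equation}
Here $\varrho_l$ has a bounded density, so $m^l$ is bounded, continuous and subharmonic.

A \emph{source} is a compactly supported $\fa$-valued measure $g$ that is a finite sum of atoms and of bounded densities on $\D$ or on circles. Put $w^g_l=w_le^{b\,e_l\cdot Gg}$ and define
\[
\avg{\wick{e^{\phi(g)}}F(\phi)}=\frac{e^{f(g)}}{\cZ(w,f)}\,\E\big[F(h+f+Gg)\,e^{-\sum_l\cM^0_l(w_l^g)}\big],\qquad \Lambda(g)=\log\avg{\wick{e^{\phi(g)}}} .
\]
If $g$ has no atoms, then $\wick{e^{\phi(g)}}=e^{\phi(g)-\frac12(g,Gg)}$ by the Cameron--Martin formula. Girsanov's formula allows us to write
\[
\cM_l^0(dx)=\mu(1-|x|^2)^{2\beta}\,\wick{e^{b\,e_l\cdot\phi(x)}}\,dx
\]
inside expectations. We call this \emph{rooting} at $x$. For $w=1$ the correlation functions are
\begin{equation}\label{eq:corr}
\Big\langle\prod_iV_{\alpha_i}(z_i)\Big\rangle=\prod_i(1-|z_i|^2)^{|\alpha_i|^2}\prod_{i<j}e^{\alpha_i\cdot\alpha_jG(z_i,z_j)}\,\exp\Lambda\Big(\sum_i\alpha_i\delta_{z_i}\Big).
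\end{equation}

We use the following standard facts about subcritical chaos \cite{RV,DKRV}. It has no atoms, and the mass of a ball has all negative moments. The mass $\cM^0_l(w_l^g)$ is a.s.\ finite if $w$ is bounded and the atoms of $g$ satisfy \eqref{eq:seiberg}. Mollified approximations converge in $L^1$.

\begin{lemma}\label{lem:concave}
The function $u\mapsto\log\cZ(we^u,f)$ is concave. For bounded $w$, every source $g$ and every integrable $v=(v_l)$,
\begin{equation}\label{eq:tangent}
\avg{\wick{e^{\phi(g)}}\,e^{\cM(1-e^v)}}\le\exp\Big(m(g)-\sum_l\varrho_l(v_l)\Big).
\end{equation}
\end{lemma}

In particular,
\begin{equation}\label{eq:barrho}
\avg{\cM_l^0(dx)}\le\bar\varrho_l(dx):=\mu(1-|x|^2)^{2\beta}e^{b\,e_l\cdot m(x)}dx .
\end{equation}
Jensen's inequality gives the complementary bound $\Lambda(g)\ge m(g)-\frac12(g,Gg)$.

Suppose that $w\le1$ and $|m|\le C_0$ on a compact set $\cK$. Apply \eqref{eq:tangent} with $v=-\one_\cK\log2$, with and without a root. For $A\subset\cK$, $s\ge1$ and bounded $g$ supported in $\cK$ this gives
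\begin{equation}\label{eq:moments}
\avg{e^{\phi(g)}}\le C_g,\qquad \avg{e^{\cM(\cK)/2}}\le C,\qquad \avg{\cM(A)^s}\le C_s\avg{\cM(A)e^{\cM(\cK)/2}}\le C_s\sum_l\int_Aw_l\,dx .
\end{equation}
The constants depend on $w$ and $f$ only through $C_0$.

\begin{lemma}\label{lem:compare}
Let $w,w'$ be bounded.
\begin{enumerate}
\item[(i)] If $w\ge w'$ and $f\le f'$, then $m[w,f]\le m[w',f']$.
\item[(ii)] If $g$ is antidominant, then $m[w,f]\le m[w^g,f]\le m[w,f]-Gg$.
\item[(iii)] Let $\Pi$ be the orthogonal projection onto $\fa_k$, and let $m^{(k)}$ denote the mean in the model of rank $k$. Then $\Pi m[w,f]\ge m^{(k)}[w,\Pi f]$.
\end{enumerate}
\end{lemma}

The next lemma says that if the mean hardly responds to the boundary values, then neither does any local observable. For $\psi$ harmonic near $\overline\D$, let $\partial_\psi$ be the derivative along $f+s\psi\varpi_k/b$ at $s=0$, for a fixed $k$. Let $\cK\subset\D$ be compact, and let $\chi_\cK\in C_c(\D)$ be nonnegative and equal to $1$ near $\cK$. Put
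\[
\mathfrak D=\partial_1\int\chi_\cK\sum_lm^l\,dx\ge0 .
\]

\begin{lemma}\label{lem:response}
Let $w$ be continuous with compact support and let $f$ be constant. Let $Y=F(Y_1,\dots,Y_j)$ be a polynomial in variables $Y_i=\phi(\zeta_i)$ or $Y_i=\cM_l(\zeta_i)$, with $\zeta_i$ continuous and supported in $\cK$. Let $Z_i=\|\zeta_i\|_\infty$ in the first case and $Z_i=\cM_l(|\zeta_i|)$ in the second. Then
\begin{align}
|\partial_\psi\avg Y|&\le C\|\psi\|_\infty\sum_i\avg{|\partial_iF|\,Z_i},\label{eq:lip}\\
|\partial_\psi\avg Y|&\le C\|\psi\|_\infty\sqrt{\mathfrak D}\,\sum_i\|\zeta_i\|_\infty\avg{|\partial_iF|^2(1+\cM(\chi_\cK))}^{1/2},\label{eq:cacc}
\end{align}
where $C$ does not depend on $w$ or $f$.
\end{lemma}

\subsection{Lattice dynamics: Proofs of Lemmas \ref{lem:concave}--\ref{lem:response}}

Replace $h$ by the discrete free field $h^N$ on $\D\cap N^{-1}\mathbb Z^2$, with covariance $G^N\to G$. Replace $M_l$ by the Wick-ordered exponential of $b\,e_l\cdot h^N$ with the same mean. Realise all fields as the square roots of their covariances applied to one white noise.

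By \cite[Theorem 25]{Shamov}, chaoses converge in $L^1$ if the tested fields converge in probability, the covariances converge in measure, and the total masses are uniformly integrable. The last condition follows from Kahane's inequality, because $G^N(x,y)\le-2\log(|x-y|\vee N^{-1})+C$. Hence, for continuous weights and smooth boundary values, the expectations in the three lemmas are limits of their lattice versions. The factor $e^{-\cM(\D)}$ provides uniform integrability for polynomials in the masses. Bounded weights, bounded harmonic $f$, and atoms then follow by approximation. So it suffices to argue on the lattice.

There the measure is proportional to $e^{-H}$, with
\[
H=\frac1{8\pi}\sum_{x\sim y}|\phi_x-\phi_y|^2+\sum_{l,x}\cM_l(x),\qquad \cM_l(x)=W_l(x)e^{b\,e_l\cdot\phi_x},
\]
where $W_l$ is proportional to $w_l$ and does not depend on the boundary values.

\begin{proof}[Proof of Lemma \ref{lem:concave}]
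After replacing $W$ by $We^u$, the function $H$ is jointly convex in $(\phi,u)$. Concavity follows from Pr\'ekopa's theorem \cite{Prekopa}. The left side of \eqref{eq:tangent} equals $e^{f(g)}\cZ(w^ge^v,f)/\cZ(w,f)$. Bound $\log\cZ$ by its tangent at $w$ and use \eqref{eq:mean}. Unbounded perturbations are handled by truncation.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:compare}]
Consider the Langevin dynamics $d\phi=-\nabla H\,d\tau+\sqrt2\,dB$. It is a strict contraction because $H$ is uniformly convex. With $\Delta$ the graph Laplacian and $\phi^0=\phi^n=0$, the drift of $\phi_x^l$ is
\[
\frac1{4\pi}\Delta\phi^l_x-b\,W_l(x)\exp\big(b(2\phi_x^l-\phi_x^{l-1}-\phi_x^{l+1})\big).
\]
This is nondecreasing in all other coordinates and in the boundary values, and nonincreasing in $W$. Solutions driven by the same noise therefore stay ordered, which proves (i).

The first inequality in (ii) is a case of (i). Tilting by $e^{\phi(g)}$ adds a nonpositive drift, and the tilted measure has mean $m[w^g,f]+Gg$. This gives the second inequality.

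For (iii), note that $\Pi e_{k+1}=-\varpi_k$ and $\Pi e_l=0$ for $l>k+1$. So $\Pi\phi$ follows the dynamics of rank $k$ with the extra drift $b\,\cM_{k+1}(x)\varpi_k\ge0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:response}]
We may assume that $\psi$ is real. Let $\mathsf d_\psi$ be the derivative of the stationary solution with respect to the boundary values. It is the stationary solution of
\[
\partial_\tau\mathsf d^l=\frac1{4\pi}\Delta\mathsf d^l-\beta\,\cM_l(x)\,e_l\cdot\mathsf d,\qquad \mathsf d=\psi\varpi_k/b\ \text{ on the boundary},
\]
and $\partial_\psi\avg Y=\E[\nabla Y\cdot\mathsf d_\psi]$. This linear system is cooperative, and positive multiples of $\rho$ are supersolutions. Hence
\[
|\mathsf d_\psi^l|\le\|\psi\|_\infty\mathsf d_1^l,\qquad 0\le\mathsf d_1^l\le C .
\]
This proves \eqref{eq:lip}. It also shows that $\E N^{-2}\sum_x\chi_\cK|\mathsf d_\psi|^2\le C\|\psi\|_\infty^2\mathfrak D$.

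Let $\chi$ be smooth, equal to $1$ on $\cK$, and supported in the interior of $\{\chi_\cK=1\}$. By stationarity, the time derivative of $\E\sum_x\chi_x^2|\mathsf d_x|^2$ vanishes. Moreover,
\[
(\chi_x^2\mathsf d_x-\chi_y^2\mathsf d_y)\cdot(\mathsf d_x-\mathsf d_y)\ge-(\chi_x-\chi_y)^2\,\mathsf d_x\cdot\mathsf d_y .
\]
Therefore
\[
\E\sum_l\cM_l\big(\chi^2(e_l\cdot\mathsf d_\psi)^2\big)\le C\,\E N^{-2}\sum_x\chi_\cK|\mathsf d_\psi|^2\le C\|\psi\|_\infty^2\mathfrak D .
\]
The derivative of $\cM_l(\zeta)$ along $\mathsf d$ is $b\,\cM_l(\zeta\,e_l\cdot\mathsf d)$, so \eqref{eq:cacc} follows from the Cauchy--Schwarz inequality.
\end{proof}

\section{Infinite boundary values}

\subsection{A uniform bound: Proof of Theorem \ref{thm:limit}}

Let $\psi$ be an automorphism of $\D$. The field $h\circ\psi$ has the law of $h$, and $1-|\psi(x)|^2=|\psi'(x)|(1-|x|^2)$. Since $bq=\kappa$, it follows that
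\begin{equation}\label{eq:mobius}
\phi\sim\nu_f\quad\Longrightarrow\quad\phi\circ\psi+Q\log|\psi'|^2\sim\nu_{f\circ\psi+Q\log|\psi'|^2}.
\end{equation}
The following bound is a probabilistic version of the Keller--Osserman estimate for the classical Liouville equation.

\begin{proposition}\label{prop:KO}
For $f\ge0$ we have $m[1,f]\ge-C\rho$ on $\D$, and $m[1,f]\le C_\cK\,\rho$ on each compact $\cK\subset\D$. The constants do not depend on $f$.
\end{proposition}

\begin{proof}
The lower bound is $m[1,f]\ge m[1,0]$. For the upper bound it suffices to consider $m_c=m[1,c\rho]$. By Lemma \ref{lem:compare}(i), $m_c$ increases and $m_c-c\rho$ decreases in $c$. Apply \eqref{eq:mobius} with $\psi(0)=z\in\cK$. The new boundary values differ from $c\rho$ by at most $C_\cK\rho$, so $|m_c(z)-m_c(0)|\le C_\cK$. By \eqref{eq:mean}, $\sum_l\varrho_l(B)\le C_1$ for $B=D_{1/2}$, uniformly in $c$.

It remains to bound $m_c(0)$. Let $\avg\cdot'$ correspond to the weight $\one_{\D\setminus B}$. Its mean $m'\ge m_c$ is harmonic and radial on $B$, hence constant there. Put $L=\max_lb\,e_l\cdot m'(0)$ and $Z=\cM^0(B)$, and suppose that $L\ge0$. By \eqref{eq:barrho}, $\avg Z'\le Ce^L$. The function $s\mapsto\log\avg{e^{-e^sZ}}'$ is concave, with slope at least $-C_1$ at $s=0$. By Jensen's inequality,
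\begin{equation}\label{eq:KOlower}
\log\avg{e^{-Z}}'\ge\log\avg{e^{-e^{-L}Z}}'-C_1L\ge-C-C_1L .
\end{equation}

Under $\avg\cdot'$, the field in $B$ is the sum of a free field on $B$ and an independent harmonic function $\mathfrak h$. Let $l$ attain the maximum in $L$, and let $\tilde M$ be the chaos of colour $l$ of that free field, restricted to $D_{1/4}$. For $p>0$, Jensen's inequality gives
\[
Z^{-p}\le C_p\,\tilde M(D_{1/4})^{-p-1}\int e^{-pb\,e_l\cdot\mathfrak h}\,d\tilde M .
\]
The value $\mathfrak h(x)$ is an average of $\phi$ over $\partial B$. So \eqref{eq:tangent} gives $\avg{e^{-pb\,e_l\cdot\mathfrak h(x)}}'\le C_pe^{-pL}$ on $D_{1/4}$. Hence $\avg{e^{-Z}}'\le C_p\avg{Z^{-p}}'\le C_pe^{-pL}$. For $p>C_1$, this and \eqref{eq:KOlower} bound $L$. Each $\omega_l$ is a positive combination of the simple roots, so $m_c(0)\le m'(0)\le C\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
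Let $w=1$ and $f\ge0$, and let $g$ be a source whose atoms satisfy \eqref{eq:seiberg}. Write $g=g_+-g_-$, taking positive and negative parts of the coefficients in the basis $(\omega_l)$. Then $g_\pm$ are dominant. Whenever the weights are bounded,
\begin{equation}\label{eq:dLambda}
\partial_s\Lambda(g_0+sg_1)=m[w^{g_0+sg_1},f](g_1).
\end{equation}
By Lemma \ref{lem:compare}(i), $\Lambda(-g_-)$ is therefore decreasing in $f$, and $\Lambda(g)-\Lambda(-g_-)$ is increasing in $f$. For the second claim, first smear the atoms of $g_+$ over small circles.

Both quantities are bounded. Indeed, $\Lambda(g)\le m(g)\le C$. Smearing the atoms of $g_-$ to obtain $\tilde g_-$ increases the weights. Thus
\[
\Lambda(-g_-)\ge\Lambda(-\tilde g_-)\ge-m(\tilde g_-)-\tfrac12(\tilde g_-,G\tilde g_-)\ge-C .
\]
Every $f$ lies between two multiples of $\rho$. So $\Lambda(g)$ has a finite limit $\Lambda_\infty(g)$ as $f\to\infty$. This gives the convergence of \eqref{eq:corr} and of the Laplace transforms of $\nu_f$. Tightness follows from \eqref{eq:tangent}, and invariance from \eqref{eq:mobius}.
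\end{proof}

From now on we \emph{define} $U(\alpha)=e^{\Lambda_\infty(\alpha\delta_0)}$. By Lemma \ref{lem:concave}, $\log U$ is concave. The identity \eqref{eq:mobius} gives
\begin{equation}\label{eq:covariance}
e^{\Lambda_\infty(\alpha\delta_z)}=U(\alpha)(1-|z|^2)^{-2\alpha\cdot Q},\qquad \lim_{f\to\infty}m[1,f](z)=-2Q\log(1-|z|^2)+\mathrm{const}.
\end{equation}
To prove Theorem \ref{thm:main} it remains to identify $U$.

\subsection{Estimates near an insertion}

\begin{lemma}\label{lem:local}
Let $w\le1$ and $|m|\le C_0$ on $D_{1/2}$. Let $|x_0|,\delta\le1/8$. Let $g=\alpha\sigma+\alpha'\sigma'$, where $\alpha$ is antidominant, $\alpha'$ satisfies \eqref{eq:seiberg}, and $\sigma,\sigma'$ are probability measures on $D_{1/4}$. Assume that $|G\sigma'-\min(G(x_0,\cdot),A)|\le C_0$ for some $A\in[0,\infty]$. Let $v$ be supported in $D_{1/2}$ with $\int|v|\le C_0$. Then there are $s\in(0,1)$ and $\varsigma>0$ such that
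\[
\big\langle\wick{e^{\phi(g)}}\,\cM^0(B(x_0,\delta))^s\,e^{\cM(1-e^v)}\big\rangle\le C\delta^\varsigma .
\]
The constants are locally uniform in $\alpha,\alpha'$ and otherwise depend only on $C_0$.
\end{lemma}

\begin{proof}
Let $Z$ be the $\cM_l^0$-mass of the annulus $\ell/2\le|x-x_0|<\ell$. Let $\sigma_\ell$ be the uniform probability measure on its outer circle, and put $Y=\ell^{2\kappa}e^{b\,e_l\cdot\phi(\sigma_\ell)}$. We use
\[
Z^s\le Y^s+ZY^{s-1}.
\]
After rooting $Z$, each term is an exponential of the field. By \eqref{eq:tangent} it is bounded by a constant times its Gaussian factor.

Put $p=\kappa-b(e_l\cdot\alpha')_+>0$. We have $(\sigma_\ell,G\sigma_\ell)=2\log(1/\ell)+O(1)$. For $x$ in the annulus we also have
\[
e_l\cdot Gg(x)\le e_l\cdot(g,G\sigma_\ell)+C,\qquad e_l\cdot(g,G\sigma_\ell)\le2(e_l\cdot\alpha')_+\log(1/\ell)+C .
\]
The first term thus contributes at most $C\ell^{2sp-2\beta s^2}$. For the second, the exponent of $\ell$ is
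\[
2+2\kappa(s-1)-2\beta(s-1)^2-4\beta(s-1)-2s(\kappa-p)=2sp-2\beta s^2 .
\]
Choose $s$ small and sum over colours and dyadic annuli.
\end{proof}

\begin{lemma}\label{lem:regular}
\begin{enumerate}
\item[(i)] $U$ is real analytic on the region \eqref{eq:seiberg}.
\item[(ii)] Let $\alpha$ be antidominant and let $\alpha'$ satisfy \eqref{eq:seiberg}. Then $\Lambda_\infty(\alpha\delta_0+\alpha'\delta_x)\to\log U(\alpha+\alpha')$ as $x\to0$, locally uniformly in $\alpha$.
\item[(iii)] If $w\le1$ and $|m|\le C_0$ on $D_{1/2}$, then $\avg{\cM(|x|^{-1}\one_{D_{1/2}})^2}\le C(C_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We adapt an argument of \cite{KRV}. Let $w=1$, $f\ge0$, and let $\sigma_T$ be uniform on $|x|=e^{-T}$. The function $U_T(\alpha)=\avg{\wick{e^{\alpha\cdot\phi(\sigma_T)}}}$ is entire and locally bounded, uniformly in $f$. Put $v_l=b(e_l\cdot\alpha)\,G(\sigma_T-\sigma_{T+1})$. This function is bounded and supported in $\overline D_{e^{-T}}$. If $\operatorname{Im}\alpha$ is small, then $\operatorname{Re}e^{v_l}\ge c>0$ and
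\[
U_T(\alpha)-U_{T+1}(\alpha)=\avg{\wick{e^{\alpha\cdot\phi(\sigma_{T+1})}}\,(e^{\cM(1-e^v)}-1)} .
\]
With $Z=\cM(D_{e^{-T}})$, the last factor is at most $CZ^se^{(1-c)Z}$ in absolute value. By Lemma \ref{lem:local}, the difference is at most $C\exp((|\operatorname{Im}\alpha|^2-\varsigma)T)$. So $e^{\Lambda(\alpha\delta_0)}$ extends holomorphically, with a uniform bound, to a complex neighbourhood that does not depend on $f$. Vitali's theorem gives (i).

(ii) Let $g=\alpha\delta_0+\alpha'\delta_x$ with $|x|\le\delta/2$. Let $\tilde g$ be obtained by replacing the two atoms by their harmonic measures on $\partial D_\delta$. The weights $w^g$ and $w^{\tilde g}$ agree outside $D_\delta$, and $\int|Gg-G\tilde g|\le C$. Use $|e^{-Z}-e^{-Z'}|\le|Z-Z'|^se^{-\min(Z,Z')}$, and apply Lemma \ref{lem:local} to $g$ and to $\tilde g$, with $v$ chosen so that the damping weight is $\min(w^g,w^{\tilde g})$. This gives
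\[
|e^{\Lambda(g)}-e^{\Lambda(\tilde g)}|\le C\delta^\varsigma,
\]
uniformly in $f$, including at $x=0$. On bounded densities on $\partial D_\delta$, the function $\Lambda$ is concave and locally bounded, hence locally Lipschitz, uniformly in $f$. Let $x\to0$ and then $\delta\to0$.

(iii) Let $A_j=\{2^{-j-1}\le|x|<2^{-j}\}$, with $j$ large. Root one factor of $\cM(A_j)^2$ at a point $x\in A_j$ of colour $l$. The charge $be_l$ satisfies \eqref{eq:seiberg} because $2b<q$. Under the rooted measure, $\cM(A_j)$ has $s$-th moment at most $C2^{-j\varsigma}$ by Lemma \ref{lem:local}, and bounded second moment by \eqref{eq:tangent}. H\"older's inequality gives $\avg{\cM(A_j)^2}\le C2^{-j(2+\varsigma')}$ with $\varsigma'>0$. Now sum using Minkowski's inequality.
\end{proof}

\section{The spin-three identity}

\subsection{Statistics and the Ward identity}

We use the coordinate $x=e^{-\xi}$, $\xi=t+\ii\theta$. In this section $f$ is constant and
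\[
\cM_k=(2\sinh t)^{2\beta}e^{u_k}\,\wick{e^{b\,e_k\cdot h}}\,dt\,d\theta ,
\]
where $e^{u_k}$ is smooth with compact support in $0<t<\infty$. In addition there may be a \emph{top point} $z=e^{-\eta}$, to which we give the colour $n$. It stands for the source $-b\omega_r\delta_z$, so it multiplies $w_r$ by $e^{-\beta G(z,\cdot)}$.

It is convenient to compute with finite configurations of coloured points. A \emph{statistic} is a linear combination of sums of kernels over tuples of distinct points with prescribed colours $k_1,\dots,k_j\le r$. We define
\[
\Big[\sum\zeta(x_1,\dots,x_j)\Big]=(-1)^j\,\E\Big[e^{-\cM(\D)}\int\zeta\,d\cM_{k_1}\cdots d\cM_{k_j}\Big]
\]
and extend linearly. In particular $[1]=\cZ$. A statistic determines its symmetrised kernels, and the chaoses have no atoms. So $[\cdot]$ is well defined, and identities between statistics may be checked on finite configurations.

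Let $N_k(\psi)$ be the sum of $\psi$ over the points of colour $k$. Thus $N_n(\psi)=\psi(z)$ if the top point is present, and $N_n=0$ otherwise. Multiplying $w_k$ by $e^{s\psi}$ and differentiating at $s=0$ turns $[\Phi]$ into $[\Phi N_k(\psi)]$.

Each point $\xi$ has a mirror image $\xi^*=-\bar\xi$. The index $i\in k$ runs over the points of colour $k$, with sign $\sigma_i=1$, and over their images, with sign $\sigma_i=-1$. Accordingly, $\partial_i$ is $\partial_\xi$ or $\partial_{\xi^*}=-\partial_{\bar\xi}$. Note that $\sum_{i\in k}\sigma_i=0$. Put
\[
K(\xi)=\tfrac12\coth\tfrac\xi2,\quad K_{ij}=K(\xi_i-\xi_j),\quad C_k(\xi)=\beta\sum_{j\in k}\sigma_jK(\xi-\xi_j),\quad \mathsf p_k(\xi_i)=-\sigma_i\partial_iu_k ,
\]
and $C_0=0$. We have
\begin{equation}\label{eq:dG}
\partial_iG(x,x')=-\sigma_i\sum_j\sigma_jK_{ij},
\end{equation}
where $i$ is $x$ or its image, and $j$ runs over $x'$ and its image. For a function $v$ on points and images, with $v_i=v(\xi_i)$, define
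\[
\cD_k(v)=\sum_{i\in k}\Big(\partial_iv_i+\sigma_iv_i\,(C_{k-1}+C_{k+1}-\mathsf p_k)(\xi_i)\Big)-\beta\sum_{i\ne i'\in k}\sigma_i\sigma_{i'}(v_i-v_{i'})K_{ii'} .
\]

\begin{lemma}\label{lem:ward}
For $1\le k\le r$ we have $[\cD_k(v)]=0$ if $v$ is smooth, and also if $v=C_{k\pm1}$.
\end{lemma}

\begin{proof}
First let $v$ be smooth and vanish near the top point. Mollify $h$, with covariance $G_\epsilon$. Rooting at a point $\xi$ of colour $k$ multiplies $w_l$ by $e^{\beta\,e_k\cdot e_l\,G_\epsilon(\xi,\cdot)}$. The rooted partition function is smooth in $\xi$. Multiply it by $v\,(2\sinh t)^{2\beta}e^{u_k}$, apply $\partial_i$, and integrate over $\xi$. The result is zero.

Add the identities for the point and for its image, and symmetrise the term with two points of colour $k$. By \eqref{eq:dG} this is the mollified form of $[\cD_k(v)]=0$. The derivative of $(2\sinh t)^{2\beta}$ supplies the terms in which $i'$ is the image of $i$.

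Since $|\partial G_\epsilon|\le C/|\xi-\xi'|$, the symmetrised kernel is bounded. It converges locally uniformly off the diagonal, which the limiting product measure does not charge. For adjacent colours, the Gaussian two-point density of the chaoses is bounded, so the singularity $1/|\xi-\xi'|$ is uniformly integrable. Hence we may let $\epsilon\to0$. By truncation, the identity extends to weights that are singular away from the support of $v$, provided their masses are a.s.\ finite.

For $v=C_{k\pm1}$, root at the point $\xi_0$ of colour $k\pm1$ that generates $v$. Then $w_k\le C|\xi-\xi_0|^{2\beta}$. Cut $v$ off at distance $\delta$ from $\xi_0$ and from the top point. We check that $\delta\to0$ is allowed.

Terms with one further point have densities bounded by $C|\xi-\xi_0|^{2\beta-2}$, which is integrable. The remaining singular kernels are dominated, uniformly in $\delta$, by terms
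\[
C\,|\xi'-\xi|^{-1}|\xi''-\xi|^{-1},
\]
where the colours of $\xi'$ and $\xi''$ are adjacent to that of $\xi$. Root at $\xi$, unless it is the top point. For an adjacent colour $l$, the inequality $Z^2e^{-Z}\le Z$ on dyadic annuli gives
\begin{equation}\label{eq:square}
\E\Big[\Big(\int\frac{\cM_l(d\xi')}{|\xi'-\xi|}\Big)^2e^{-\cM_l(\D)}\Big]^{1/2}\le C\sum_{j\ge0}2^j\,2^{-j(1+\beta)}<\infty .
\end{equation}
If $\xi'$ is the top point, the factor $|\xi'-\xi|^{-1}$ is simply integrable in $\xi$. So dominated convergence applies. The same argument covers smooth $v$ that do not vanish near the top point.
\end{proof}

\subsection{Summation along the Dynkin diagram}

Let $\lambda_1,\dots,\lambda_r$ be smooth functions on points and images, and put $\lambda_n=\mathsf p_n=0$. With $i,i'\in k$ and $j\in k+1$, define
\begin{align*}
\cV_k&=\beta\kappa\sum_{i,j}(\sigma_j-\sigma_i)K'(\xi_i-\xi_j),\\
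\cB_k&=\beta\sum_{i,j}\sigma_i\sigma_jK_{ij}\big((\lambda_k-\mathsf p_k)(\xi_i)-(\lambda_{k+1}+\mathsf p_{k+1})(\xi_j)\big),\\
\cS_k&=\sum_i\big(\partial_i\lambda_k-\sigma_i\lambda_k\mathsf p_k\big)(\xi_i)-\beta\sum_{i\ne i'}\sigma_i\sigma_{i'}\big(\lambda_k(\xi_i)-\lambda_k(\xi_{i'})\big)K_{ii'} .
\end{align*}

\begin{proposition}\label{prop:identity}
With $\eta=t+\ii\theta$ the coordinate of the top point,
\begin{equation}\label{eq:identity}
-\ii\partial_\theta(\partial_t+\beta\coth t)[1]+\sum_{k=1}^r[\cV_k+\cB_k+\cS_k]=0
\end{equation}
in the sense of distributions in $\eta$. Without a top point, the same identity holds with the first term omitted.
\end{proposition}

\begin{proof}
Sum the identities $[\cD_k(C_{k+1}-C_{k-1}+\lambda_k)]=0$. The products $C_{k-1}C_{k+1}$ cancel. The terms containing $\lambda$ or $\mathsf p$ add up to $\sum_k(\cB_k+\cS_k)$. The rest of the $k$-th identity is $\cI_{k,k+1}-\cI_{k,k-1}$, where, for $i,i'\in k$ and $j,j'\in l$,
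\[
\cI_{k,l}=\beta\sum_{i,j}\sigma_jK'(\xi_i-\xi_j)+\beta^2\sum_{i,j,j'}\sigma_i\sigma_j\sigma_{j'}K_{ij}K_{ij'}-\beta^2\sum_{i\ne i',\,j}\sigma_i\sigma_{i'}\sigma_j(K_{ij}-K_{i'j})K_{ii'} .
\]
We use the identities
\[
K_{ij}K_{ii'}+K_{i'j}K_{i'i}+K_{ji}K_{ji'}=\tfrac14,\qquad K^2=\tfrac14-K' .
\]
In $\cI_{k,k+1}-\cI_{k+1,k}$, the terms with three distinct indices vanish by the first identity and $\sum\sigma=0$. The other terms give $\cV_k$ by the second identity.

The sum therefore equals $\sum_k[\cV_k+\cB_k+\cS_k]+[\cI_{n,r}]$. By \eqref{eq:dG}, for $j\in n$,
\begin{equation}\label{eq:dtop}
\partial_j[1]=[\sigma_jC_r(\xi_j)],\qquad \sigma_j\partial_j^2[1]=[C_r'(\xi_j)+\sigma_jC_r(\xi_j)^2].
\end{equation}
To justify this, replace $|\xi-\eta|^{2\beta}$ by $(|\xi-\eta|^2+\delta^2)^\beta$ and use \eqref{eq:square}, which holds uniformly in $\delta$. Hence
\[
[\cI_{n,r}]=\big(\partial_\eta^2-\partial_{\eta^*}^2+2\beta K(2t)(\partial_\eta+\partial_{\eta^*})\big)[1].
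\]
Finally, $\partial_\eta+\partial_{\eta^*}=-\ii\partial_\theta$ and $\partial_\eta-\partial_{\eta^*}=\partial_t$.
\end{proof}

The terms $\cV_k$ are the violation of the spin-three symmetry. They only couple points to images. Put
\[
J_k(\psi)=N_k(\psi)-\frac k{k+1}N_{k+1}(\psi).
\]
Since $K'(\xi)=-\sum_{j\ge1}je^{-j\xi}$ for $\operatorname{Re}\xi>0$,
\begin{equation}\label{eq:V}
\cV_k=2\beta\kappa\sum_{j\ge1}j\,\big(J_k(x^j)N_{k+1}(\bar x^j)-J_k(\bar x^j)N_{k+1}(x^j)\big).
\end{equation}
The expansion first produces $N_k$ in place of $J_k$. The two expressions agree by antisymmetry. This is the key point, because $J_k(\psi)$ generates the shift of the boundary values by $\psi\varpi_k/b$.

\section{Removal of the boundary terms}

\subsection{The order of the limits}

In this section $e_k\cdot\alpha<0$ for all $k$. Let $\chi=\chi_0^2$, where $\chi_0$ is smooth and nondecreasing, vanishes on $(-\infty,1]$, and equals $1$ on $[2,\infty)$. We take
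\[
f=\frac1b\sum_kc_k\varpi_k,\quad c_k\in[L_k,2L_k],\qquad w_k=|x|^{-2b\,e_k\cdot\alpha}\,\chi(t/\epsilon_k)\,\chi(T+2-t),
\]
with or without a top point. Omitting the two factors $\chi$ gives the \emph{uncut} model. The parameters are removed in the order
\begin{equation}\label{eq:order}
T\to\infty,\quad\epsilon_1\to0,\quad L_1\to\infty,\quad\epsilon_2\to0,\quad L_2\to\infty,\quad\dots,\quad\epsilon_r\to0,\quad L_r\to\infty .
\end{equation}
Average the absolute value of a quantity over $c\in\prod_k[L_k,2L_k]$, and over $z$ in any fixed closed annulus in $\D\setminus\{0\}$ if the top point is present. We call the quantity \emph{negligible}, and write $\approx0$, if the iterated limit superior of this average is zero. It suffices that it vanish after an initial segment of \eqref{eq:order}, for all values of the later parameters.

\begin{lemma}\label{lem:uniform}
\begin{enumerate}
\item[(i)] There is $C_k$, depending only on $L_k,\dots,L_r$, such that $\bar\varrho_k\le C_k(1-|x|^2)^{2\beta}dx$. As $L_{k-1}\to\infty$, the limit superior of the density of $\bar\varrho_k$ is at most $C_k(1-|x|^2)^{2\beta+(k-1)\kappa}$, uniformly in the earlier parameters.
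\item[(ii)] The difference between $\log\cZ$ in the cut and uncut models, and the total variation distance between these models, tend to zero in the limit \eqref{eq:order}, uniformly in $c$.
\item[(iii)] For compact $\cK\subset\D$, after the limits up to and including $L_k\to\infty$, $\sup_c\sup_\cK|m|$ is bounded by a constant that depends only on $\cK$, on $L_{k+1},\dots,L_r$, and locally uniformly on $\alpha$ and $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have
\[
e_k=-\varpi_{k-1}+\frac{k+1}k\,\omega_k-\omega_{k+1}.
\]
Here $m^k\le f^k$, which depends only on $c_k,\dots,c_r$, and $m^{k+1}\ge-C$ by Lemma \ref{lem:compare}(i). The projection of $f$ onto $\fa_{k-1}$ is at least $L_{k-1}\varpi_{k-1}/b$. By Lemma \ref{lem:compare},
\[
\varpi_{k-1}\cdot m\ge\varpi_{k-1}\cdot m^{(k-1)}[1,L_{k-1}\varpi_{k-1}/b].
\]
The right side is bounded below. By \eqref{eq:covariance} in rank $k-1$, it increases to $-q(k-1)\log(1-|x|^2)+\mathrm{const}$. Insert these bounds in \eqref{eq:barrho}.

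(ii) The uncut model has density proportional to $e^{-Z}$ with respect to the cut model, where $Z\ge0$ is the omitted mass. By (i), $\avg Z\le\sum_kCC_k(\epsilon_k+e^{-2T})$. This tends to zero in the order \eqref{eq:order}.

(iii) Only the upper bound needs proof. By Lemma \ref{lem:compare}(ii) and the maximum principle, we may drop the two insertions. Deleting the colours above $k$ increases $m$. What remains is the product of a cut model of rank $k$ and a free field with mean $\sum_{l>k}c_l\varpi_l/b$.

By (ii) in rank $k$, the first factor is close in total variation to the uncut model of rank $k$. By \eqref{eq:tangent}, a smooth average of the field has Gaussian tails about its mean in both models. The two means of such an average therefore differ by a bounded amount. Conclude with Proposition \ref{prop:KO} and subharmonicity.
\end{proof}

\subsection{Dipoles}

For $E\in\mathbb C^n$, multiply $w_k$ by $e^{u_k^E}$, where
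\[
u^E_k=(e_k\cdot E)(x^{-1}-\bar x)+\text{complex conjugate}.
\]
Let $\sE^E[\Phi]$ be the resulting value of $[\Phi]$, divided by the partition function at $E=0$, and let $\sE=\sE^0$. We only use the Taylor coefficients of orders $1$, $E$, $\bar E$ and $E\bar E$. Put
\[
O_k=N_k(x^{-1}-\bar x),\qquad \bar X_k=N_k(\bar x)\qquad(1\le k\le r),
\]
set both to zero for $k=0,n$, and let $d_j=O_j-O_{j-1}$. Differentiation in $E_j$ inserts $d_j$.

The dipole can be made local. Let $\zeta_0=\chi_*/x$, with $\chi_*$ smooth, radial, supported in $D_{1/2}$ and equal to $1$ near $0$. Then $x^{-1}-\bar x=\zeta_0+Gg_0$, with $g_0$ smooth and supported in $D_{1/2}$. Moreover, $\int\psi g_0=\partial_x\psi(0)$ for harmonic $\psi$. Accordingly,
\[
u_k^E=\zeta_k+b\,e_k\cdot Gg,\qquad \zeta_k=2\operatorname{Re}\big((e_k\cdot E)\zeta_0\big),\qquad g=\frac2b\operatorname{Re}(Eg_0),
\]
where in $g$ we project $E$ onto the complexification of $\fa$. By the Cameron--Martin formula,
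\begin{equation}\label{eq:localform}
\sE^E[\Phi]=e^{-f(g)-\frac12(g,Gg)}\big\langle e^{\phi(g)}e^{\cM(1-e^\zeta)}\,\tilde\Phi\big\rangle .
\end{equation}
Here $\tilde\Phi$ is the integral of the kernels of $\Phi$ against products of the measures $-e^{\zeta_k}\cM_k$. Note that $f(g)=0$ for constant $f$.

The Taylor coefficients of \eqref{eq:localform} involve $\phi(g_0)$, at most two factors with kernel $\zeta_0$ or $\bar\zeta_0$, or one factor with kernel $|\zeta_0|^2$. We have $w_k\le|x|^\varsigma$ for some $\varsigma>0$. Summing \eqref{eq:moments} over dyadic annuli gives $s>2$ such that
\begin{equation}\label{eq:dipolemoments}
\avg{\cM(|x|^{-1}\one_{D_\delta})^s}+\avg{\cM(|x|^{-2}\one_{D_\delta})^{s/2}}\le C\delta^{\varsigma'},\qquad \delta\le1/2,
\end{equation}
with $\varsigma'>0$. The constant depends only on $\alpha$ and on the bound for $m$ on $D_{1/2}$.

\begin{proposition}\label{prop:J}
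Let $\psi$ be $x^j$ or $\bar x^j$ with $j\ge1$, and let $\Phi$ be $1$ or $N_{k+1}(\bar\psi)$. Coefficientwise in $E$,
\begin{equation}\label{eq:J}
\sE^E[J_k(\psi)\Phi]\approx-\frac1\beta\Big((\varpi_k\cdot E)\,\partial_x\psi(0)+(\varpi_k\cdot\bar E)\,\partial_{\bar x}\psi(0)\Big)\sE^E[\Phi].
\end{equation}
For $\Phi=N_{k+1}(\bar\psi)$, the errors remain negligible after multiplication by $j$ and summation over $j$.
\end{proposition}

\begin{proof}
Let $R(z)=\exp\big(\Lambda(-b\omega_r\delta_z)\big)$, computed with the weights $w$. Put $R=1$ if there is no top point. The shift $\partial_\psi$ inserts $J_k(\psi)$, apart from the contribution of the top point when $k=r$. That contribution comes from the factor $e^{-b\omega_r\cdot f(z)}$ in $R$, because $\omega_r\cdot\varpi_k=\frac rn\one_{k=r}$. Without the top point, $\partial_\psi\log\cZ=0$ by rotation invariance. Hence
\begin{equation}\label{eq:Jexact}
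\sE^E[J_k(\psi)\Phi]=\partial_\psi\sE^E[\Phi]+\sE^E[\Phi]\,\partial_\psi\log R .
\end{equation}

Fix the parameters after $L_k$ in \eqref{eq:order}. Let $\cK$ contain $D_{1/2}$ and the support of colour $k+1$. Lemma \ref{lem:uniform}(iii) bounds $m$ near $\cK$, and it bounds $\log R$ by \eqref{eq:dLambda}. So \eqref{eq:moments} and \eqref{eq:dipolemoments} hold with constants independent of $L_k$.

Both $m$ and $-\log R$ are increasing in $f$. Thus $|\partial_\psi\log R|\le2|\partial_{c_k}\log R|$, and
\[
\frac1{L_k}\int_{L_k}^{2L_k}\big(\mathfrak D+|\partial_{c_k}\log R|\big)\,dc_k\le\frac C{L_k}.
\]
The last term of \eqref{eq:Jexact} is therefore negligible.

Now apply $\partial_\psi$ to \eqref{eq:localform}. The factor $e^{-f(g)}$ produces the right side of \eqref{eq:J}. What is left are derivatives $\partial_\psi\avg Y$ of the kind in Lemma \ref{lem:response}. Split the singular kernels into a part supported in $D_\delta$ and a bounded part. Terms containing the first part tend to zero with $\delta$, uniformly, by \eqref{eq:lip}, \eqref{eq:dipolemoments} and H\"older's inequality. The other terms are at most $C_\delta\sqrt{\mathfrak D}$ by \eqref{eq:cacc}. Let $L_k\to\infty$ and then $\delta\to0$.

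For $\Phi=N_{k+1}(\bar\psi)$, all these bounds carry the factor $\sup_\cK|x|^j$. This justifies the summation over $j$.
\end{proof}

\subsection{The cut-off errors}

We now specialise \eqref{eq:identity}. Put
\[
\mathsf a_j(\xi)=a_j-E_je^\xi-\bar E_je^{-\xi},\qquad \tau_k=\tfrac12\partial_t\log\chi(t/\epsilon_k),\qquad \tau^T=\tfrac12\partial_t\log\chi(T+2-t).
\]
The functions $\tau$ take the same value at a point and at its image. For our weights,
\[
\mathsf p_k=\mathsf a_k-\mathsf a_{k+1}-\tau_k-\tau^T,\qquad\text{and we choose}\qquad \lambda_k=\mathsf a_k+\mathsf a_{k+1}+\tau_k\one_{k\ge2}.
\]
With this choice $\tau_k$ does not appear in $\cB_{k-1}$. Since $\tau_k$ is unbounded, we first replace $\chi$ by $\chi+\delta$ in its denominator. The bound \eqref{eq:taukernel} below holds uniformly in $\delta$, so we may let $\delta\to0$.

Let $\cE$ be the sum of the terms of $\sum_k(\cB_k+\cS_k)$ that contain some $\tau$. The other terms are computed from
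\[
K_{ij}(e^{\pm\xi_i}-e^{\pm\xi_j})=\pm\tfrac12(e^{\pm\xi_i}+e^{\pm\xi_j}),\qquad\sum_{i\in k}\sigma_i=0 .
\]
They vanish in $\cB_k$ for $k<r$. In $\cS_k$ they equal
\[
\sum_{i\in k}\Big(\kappa\,(\mathsf a_k+\mathsf a_{k+1})'-\sigma_i(\mathsf a_k^2-\mathsf a_{k+1}^2)\Big)(\xi_i).
\]
Now use $\sum_{i\in k}\sigma_ie^{\xi_i}=O_k$ and $\sum_{i\in k}e^{\xi_i}=O_k+2\bar X_k$. Modulo terms of order $E^2$ and $\bar E^2$,
\begin{equation}\label{eq:BS}
\sum_k(\cB_k+\cS_k)=\cE+\sum_{j=1}^n\big(E_j\cT_j-\bar E_j\overline{\cT_j}\big)+2\sum_{j\in n}\sigma_j\big(E_ne^{\xi_j}+\bar E_ne^{-\xi_j}\big)C_r(\xi_j),
\end{equation}
where
\begin{equation}\label{eq:T}
\cT_j=2a_jd_j-\kappa(O_j+O_{j-1})-2\kappa(\bar X_j+\bar X_{j-1}).
\end{equation}
The last sum in \eqref{eq:BS} is absent if there is no top point.

\begin{proposition}\label{prop:E}
Coefficientwise in $E$, we have $\sE^E[\cE]\approx0$. The same holds after multiplication by $R$.
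\end{proposition}

\begin{proof}
The factor $R$ is bounded at each stage, so we ignore it.

The terms with $\tau^T$ contain a point with $t\in[T,T+1]$, and at most one kernel $K$ joining it to an adjacent colour. Each derivative in $E$ costs at most $Ce^T(1+\cM(\D))$. The powers of $\cM(\D)$ are absorbed by $e^{-\cM(\D)}$. With the other parameters fixed, the Gaussian expectation is thus $O(e^{2T}e^{-(2+\varsigma)T})$, which tends to zero.

Next consider $\tau_k$, and write $\epsilon=\epsilon_k$ and $\chi_k=\chi(t/\epsilon)$. The terms $\partial_i\tau_k$ and $\sigma_i\tau_k^2$ cancel between a point and its image. The other one-point terms, and the terms of $\cB_k$, are at most $C|\tau_k|$. Indeed, colour $k+1$ lies at a distance from $\{t\le2\epsilon\}$ that does not depend on $\epsilon$. Also $|\tau_k|\chi_k\le C/\epsilon$.

For $k\ge2$ there are also terms with two points of colour $k$. Because $\chi=\chi_0^2$, their kernel satisfies
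\begin{equation}\label{eq:taukernel}
|\tau_k(\xi_i)-\tau_k(\xi_{i'})|\,|K_{ii'}|\,\chi_k(\xi_i)\chi_k(\xi_{i'})\le C\epsilon^{-2}\big(\chi_k(\xi_i)+\chi_k(\xi_{i'})\big).
\end{equation}
It vanishes unless one of the two points has $t\le2\epsilon$.

By \eqref{eq:localform}, the contribution of $\tau_k$ is therefore at most
\[
C\epsilon^{-\min(k,2)}\,\big\langle\cM^0_k(t\le2\epsilon)\;\Xi\big\rangle ,
\]
where
\[
\Xi=\big(1+|\phi(g_0)|+\cM_k(\D)+\cM_{k+1}(\D)\big)^3\big(1+\cM(|\zeta_0|)^2+\cM(|\zeta_0|^2)\big)
\]
and $\cM_n=0$. Root at the point in the boundary layer. Apply \eqref{eq:tangent}, halving all weights on $D_{1/2}$ and the weights of colours $k,k+1$ everywhere. By Lemma \ref{lem:uniform}, the cost of this is bounded independently of $\epsilon$. The proofs of \eqref{eq:moments} and \eqref{eq:dipolemoments} then apply to the rooted measure and give
\[
\avg{\cM_k^0(dx)\,\Xi}\le C\bar\varrho_k(dx).
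\]
By Lemma \ref{lem:uniform}(i), the contribution is $O(\epsilon^{2\beta})$ for $k=1$. For $k\ge2$, after $L_{k-1}\to\infty$, it is $O(\epsilon^{2\beta+(k-1)\kappa-1})$. Both tend to zero with $\epsilon$.
\end{proof}

\section{Proofs of the exact formulas}

\subsection{The degenerate insertion: Proof of Theorem \ref{thm:two}}

Let the top point be present. From \eqref{eq:J} at $E=0$ we get $\sE[J_k(\bar x)]\approx0$, and hence
\[
\sE[N_k(\bar x)]\approx\frac kn\,\bar z .
\]
By \eqref{eq:V} and \eqref{eq:J},
\[
\sum_k\sE[\cV_kd_j]\approx-2\kappa\sum_{k=1}^r(\varpi_k\cdot\sv_j)\frac{k+1}n\,\bar z=-2\kappa\,\frac{n+1-2j}n\,\bar z .
\]
The term $-2\kappa(\bar X_j+\bar X_{j-1})$ in \eqref{eq:T} contributes $-2\kappa\frac{2j-1}n\bar z$ for $j<n$, and $-2\kappa\frac{n-1}n\bar z$ for $j=n$. The two contributions add up to $-2\kappa\bar z\one_{j<n}$.

By rotation covariance, $R$ is radial and $R\,\sE[O_j]=e^{\ii\theta}o_j(t)$, with $o_0=o_n=0$. Take the coefficient of $E_j$ in \eqref{eq:identity} and use \eqref{eq:BS}, \eqref{eq:dtop} and Proposition \ref{prop:E}. The partition function with the top point is a constant multiple of $R$. We obtain, for $1\le j\le n$,
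\begin{equation}\label{eq:system}
(\partial_t+\beta\coth t+2a_j)(o_j-o_{j-1})-\kappa(o_j+o_{j-1})\approx2\kappa e^{-t}R\,\one_{j<n}-2\sinh t\;\partial_tR\;\one_{j=n}.
\end{equation}
Put $y=e^{-2t}=|z|^2$, $\vartheta=y\partial_y$, and $S_j=(1-y)^\beta(R+y^{-1/2}o_j)$ for $0\le j\le r$. Since $\coth t=1+2y/(1-y)$ and $a_n=0$, the system \eqref{eq:system} becomes
\[
(\vartheta+1-a_j)S_j\approx(\vartheta-a_j-\beta)S_{j-1}\quad(1\le j\le r),\qquad \vartheta S_0\approx y(\vartheta-\beta)S_r .
\]
Apply $\prod_{j\le r}(\vartheta-a_j)$ to the last relation and use $(\vartheta-a)y=y(\vartheta+1-a)$. This eliminates $S_1,\dots,S_r$. All errors remain negligible when tested against a smooth function of compact support.

By Lemma \ref{lem:uniform} and Theorem \ref{thm:limit}, $R$ converges boundedly to
\[
R_\alpha(z)=\exp\big(\Lambda_\infty(\alpha\delta_0-b\omega_r\delta_z)-\Lambda_\infty(\alpha\delta_0)\big).
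\]
Therefore $S=(1-y)^\beta R_\alpha$ solves the hypergeometric equation
\begin{equation}\label{eq:ODE}
\prod_{j=1}^n(\vartheta-a_j)\,S=y\prod_{j=1}^n(\vartheta-a_j-\beta)\,S
\end{equation}
on $(0,1)$, in the sense of distributions. By Lemma \ref{lem:regular}(ii), applied away from $0$ as well through \eqref{eq:mobius}, or directly from the locally uniform bounds on $\varrho_l$, the function $S$ is continuous. So it is a classical solution.

We now determine the behaviour of $S$ at $y=1$. By \eqref{eq:dLambda} and Lemma \ref{lem:compare}(ii),
\[
b\,(\omega_r\cdot\alpha)\,G(0,z)\le\log\frac{R_\alpha(z)}{R_0(z)}\le0 .
\]
By \eqref{eq:covariance}, $R_0(z)=U(-b\omega_r)(1-y)^{r\kappa}$. Since $G(0,z)\to0$ as $y\to1$,
\[
S(y)\sim U(-b\omega_r)\,(1-y)^{n\kappa-1}.
\]
The exponents of \eqref{eq:ODE} at the regular singular point $y=1$ are $0,1,\dots,n-2$ and $n\kappa-1$. So this asymptotic behaviour determines the solution.

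The function $\Theta_\alpha$ solves \eqref{eq:ODE}, because its Mellin transform \eqref{eq:Theta} satisfies the corresponding recursion. As a convolution, it is asymptotic to $(1-y)^{n\kappa-1}/\Gamma(n\kappa)$. Hence
\[
S=\Gamma(n\kappa)\,U(-b\omega_r)\,\Theta_\alpha .
\]
Together with \eqref{eq:corr}, this proves Theorem \ref{thm:two}.\qed

\medskip

Let $y\to0$. Since $a_n=0$ and $a_j>0$ for $j<n$, the convolution has the limit
\[
\Theta_\alpha(0+)=\frac1{\Gamma(\kappa)}\prod_{j<n}\frac{\Gamma(a_j)}{\Gamma(a_j+\kappa)}.
\]
By Lemma \ref{lem:regular}(ii), we obtain the first shift relation:
\begin{equation}\label{eq:shift1}
\frac{U(\alpha-b\omega_r)}{U(\alpha)}=\mathrm{const}\cdot\prod_{j=1}^r\frac{\Gamma(a_j)}{\Gamma(a_j+\kappa)} .
\end{equation}

\subsection{Shift relations on hyperplanes}

\begin{proposition}\label{prop:shift2}
Suppose that $e_k\cdot\alpha=0$ and $e_l\cdot\alpha<0$ for $l\ne k$. Then
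\begin{equation}\label{eq:shift2}
\frac{U(\alpha+be_k)}{U(\alpha)}=\frac\kappa{\pi\mu\beta}\prod_{l<k}\frac{a_l-a_k+\kappa}{a_l-a_k}\prod_{l>k+1}\frac{a_{k+1}-a_l+\kappa}{a_{k+1}-a_l}.
\end{equation}
\end{proposition}

\begin{proof}
First let $e_l\cdot\alpha<0$ for all $l$. We work without a top point and put $\mathsf S_{ij}=\beta\,\sE[d_i\bar d_j]$.

\emph{Step 1: a matrix equation.} Since $N_l=J_l+\frac l{l+1}N_{l+1}$ and $\omega_l=\varpi_l+\frac l{l+1}\omega_{l+1}$, the relation \eqref{eq:J} gives
\[
\beta\,\sE[N_l(\bar x)\bar d_j]\approx-\omega_l\cdot\sv_j=\frac ln-\one_{j\le l},
\]
together with its complex conjugate. Using \eqref{eq:V} and \eqref{eq:J} once more,
\begin{align*}
\beta\sum_l\sE[\cV_l\,d_i\bar d_j]&\approx2\kappa\sum_{l=0}^{r}\big((\omega_l\cdot\sv_i)(\omega_{l+1}\cdot\sv_j)-(\omega_{l+1}\cdot\sv_i)(\omega_l\cdot\sv_j)\big)\\
&=2\kappa\Big(\operatorname{sgn}(j-i)-\frac{2(j-i)}n\Big).
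\end{align*}
By \eqref{eq:T},
\[
\beta\,\sE[\cT_i\bar d_j-\overline{\cT_j}d_i]\approx2(a_i-a_j)\mathsf S_{ij}-2\kappa\sum_{l<i}\mathsf S_{lj}+2\kappa\sum_{l<j}\mathsf S_{il}+2\kappa\Big(\frac{2(j-i)}n-2\operatorname{sgn}(j-i)\Big).
\]
The sum of these two expressions is negligible, by the coefficient of $E_i\bar E_j$ in \eqref{eq:identity}.

Average $\mathsf S$ over $c$ and pass to a subsequential limit in \eqref{eq:order}. This is possible by Lemma \ref{lem:uniform}(iii) and \eqref{eq:dipolemoments}. Put
\[
\mathsf R=\mathsf S-\mathrm{Id},\qquad \mathsf H_{il}=a_i\one_{l=i}-\kappa\one_{l<i},
\]
and let $\one$ also denote the vector of ones. The relation just obtained and $\sum_jd_j=0$ read
\[
\mathsf H\mathsf R=\mathsf R\mathsf H^{\mathsf T},\qquad \mathsf R\one=-\one .
\]
Hence $\mathsf R(\mathsf H^{\mathsf T}-s)^{-1}\one=-(\mathsf H-s)^{-1}\one$. Solving the triangular systems gives
\[
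\big((\mathsf H-s)^{-1}\one\big)_i=\frac1{a_i-s}\prod_{l<i}\frac{a_l-s+\kappa}{a_l-s},\qquad \big((\mathsf H^{\mathsf T}-s)^{-1}\one\big)_i=\frac1{a_i-s}\prod_{l>i}\frac{a_l-s+\kappa}{a_l-s}.
\]
Take the residue at $s=a_k$ of the $k$-th component. This yields
\begin{equation}\label{eq:residue}
(\mathsf R\mathsf y)_k\prod_{l>k}\frac{a_k-a_l-\kappa}{a_k-a_l}=-\prod_{l<k}\frac{a_l-a_k+\kappa}{a_l-a_k}.
\end{equation}
Here $\mathsf y_k=1$, $\mathsf y_i=0$ for $i>k$, and the vector $\mathsf y$ stays bounded as $e_k\cdot\alpha\uparrow0$.

\emph{Step 2: the pole of $\mathsf R$.} Put $\varepsilon=a_k-a_{k+1}-\kappa=-b\,e_k\cdot\alpha$, and let $\varepsilon\downarrow0$. By \eqref{eq:localform} and Lemma \ref{lem:regular}(iii),
\[
\sE[O_l\bar O_{l'}]=-\one_{l=l'}\,\varrho_l(|\zeta_0|^2)+O(1),
\]
and the error is uniform in $\varepsilon$ in the limit \eqref{eq:order}. For $l\ne k$ the first term is bounded too. For $l=k$, Lemma \ref{lem:uniform}(ii) and \eqref{eq:dipolemoments} allow us to pass to the uncut model. There $\varrho_k(|\zeta_0|^2)$ converges to
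\[
\mu\int\chi_*^2\,|x|^{2\varepsilon-2}(1-|x|^2)^{2\beta}\exp\big(\Lambda_\infty(\alpha\delta_0+be_k\delta_x)-\Lambda_\infty(\alpha\delta_0)\big)\,dx .
\]
By Lemma \ref{lem:regular}, $\varepsilon$ times this integral tends to $\pi\mu\,U(\alpha+be_k)/U(\alpha)$, evaluated on the hyperplane. Therefore
\[
\varepsilon\,\mathsf R\longrightarrow-\pi\mu\beta\,\frac{U(\alpha+be_k)}{U(\alpha)}\;e_ke_k^{\mathsf T}.
\]
In \eqref{eq:residue}, the factor with $l=k+1$ equals $\varepsilon/(\kappa+\varepsilon)$, and $e_k\cdot\mathsf y=1$. Letting $\varepsilon\to0$ gives \eqref{eq:shift2}.
\end{proof}

\subsection{The one-point function: Proof of Theorem \ref{thm:main}}

Let $U_*$ be the right side of \eqref{eq:FR}. We first check that it satisfies \eqref{eq:shift1} and \eqref{eq:shift2}. Up to a constant and the exponential prefactor,
\[
U_*=\prod_{i<j}\mathsf u(a_i-a_j),\qquad \mathsf u(a)=\frac1{\Gamma(1+a)\Gamma(a/\beta)},\qquad \frac{\mathsf u(a+\beta)}{\mathsf u(a)}=\frac{\beta\,\Gamma(a)}{\Gamma(a+\kappa)} .
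\]
The shift $\alpha\to\alpha-b\omega_r$ adds $\beta$ to $a_i-a_n$ for all $i<n$, and fixes the other differences. This gives \eqref{eq:shift1}, possibly with another constant.

The shift $\alpha\to\alpha+be_k$ acts on differences as $a_k\to a_k-\beta$ and $a_{k+1}\to a_{k+1}+\beta$. Suppose that $a_k-a_{k+1}=\kappa$. Each $l\notin\{k,k+1\}$ contributes
\[
\frac{\mathsf u(a+\beta)}{\mathsf u(a)}\,\frac{\mathsf u(a+1)}{\mathsf u(a+\kappa)}=\frac{a+\kappa}a,
\]
with $a=a_l-a_k$ if $l<k$, and $a=a_{k+1}-a_l$ if $l>k+1$. The root $e_k$ contributes
\[
\frac{\mathsf u(1-\beta)}{\mathsf u(1+\beta)}=\frac\kappa\beta\,\frac{\Gamma(\beta)}{\Gamma(1-\beta)} .
\]
Together with the prefactor, this is exactly \eqref{eq:shift2}.

Put $P=Q-\alpha$ and $P_k=e_k\cdot P$. The function $F=\log(U/U_*)$ is real analytic on $\{P_1,\dots,P_r>0\}$. By analytic continuation,
\begin{equation}\label{eq:Fshifts}
F(P+b\omega_r)-F(P)\ \text{is constant},\qquad F(P-be_k)=F(P)\ \text{ whenever }P_k=q .
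\end{equation}
The point $P-be_k$ lies in the domain because $q>2b$.

We claim that if $F(P+b\omega_k)-F(P)$ is constant, then $\partial_{P_k}F$ is constant. Indeed, $\partial_{P_k}^2F$ is then periodic in $P_k$ with mean zero. Since $\log U$ is concave,
\[
\partial_{P_k}^2F\le-\partial_{P_k}^2\log U_*,
\]
and the right side tends to zero as $P_k\to\infty$. By periodicity $\partial_{P_k}^2F\le0$ everywhere, so it vanishes. Thus $\partial_{P_k}F$ equals the constant increment divided by $b$.

By \eqref{eq:Fshifts}, the claim applies for $k=r$. Let $k<r$ and suppose that $\partial_{P_l}F$ is constant for all $l>k$. We have
\[
-e_{k+1}=\omega_k-2\omega_{k+1}+\omega_{k+2}.
\]
So the second relation in \eqref{eq:Fshifts}, for the index $k+1$, shows that $F(P+b\omega_k)-F(P)$ is constant on the hyperplane $P_{k+1}=q$. This difference does not depend on $P_{k+1}$, so it is constant everywhere. The claim then applies to $k$.

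By induction, $F$ is affine. The second relation in \eqref{eq:Fshifts} gives $e_k\cdot\nabla F=0$ for every $k$, so $F$ is constant. Since $U(0)=U_*(0)=1$, we conclude that $U=U_*$. With \eqref{eq:corr} and \eqref{eq:covariance}, this proves Theorem \ref{thm:main}.\qed

\end{document}
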